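\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}

\title{Newton polytopes of Grothendieck polynomials via Borel closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the support of the Grothendieck polynomial $\fG_w$ of an arbitrary permutation. Multiply a generic upper triangular matrix by a generic matrix supported on the Rothe diagram of $w$. Then $\mathbf x^\gamma$ occurs in $\fG_w$ exactly when it is a multiple of a monomial of $\fS_w$ and the product matrix has an algebraically independent set of entries with $\gamma_i$ elements in row $i$, for every $i$. We show that this condition can be tested in deterministic polynomial time, and that it includes the nonvanishing of Littlewood--Richardson coefficients as a special case. Along the way, we identify the top degree part of $\fG_w$ with a Demazure atom.
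\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck polynomials $\fG_w$ of Lascoux and Sch\"utzenberger \cite{LS82} are the $K$-theoretic analogues of the Schubert polynomials $\fS_w$. One knows exactly which monomials occur in $\fS_w$. Fink--M\'esz\'aros--St.\ Dizier \cite{FMS18} read them off from the Rothe diagram $D(w)$, and Adve--Robichaux--Yong \cite{ARY21} recognize them in polynomial time. This paper proves counterparts of both results for $\fG_w$.

Chou and Setiabrata \cite{CS25} showed that when $w$ is a fireworks permutation,
\begin{equation}\label{eqn:fireworks}
\supp(\fG_w)=\bigcup_{\alpha\in\supp(\fS_w)}[\alpha,\wt(\overline{D(w)})].
\end{equation}
Here $\overline{D(w)}$ is the upwards closure of $D(w)$, the weight $\wt$ counts boxes by row, and intervals are taken in the componentwise order on $\ZZ^n$. The support is also known for vexillary $w$ \cite{HMSS24}, and Hafner \cite{Haf26} describes the support of the top degree part $\fG_w^\tp$ for further families.

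For arbitrary $w$, Nguyen-Dang and Wang \cite{NW26} recently proved that $\supp(\fG_w)$ is the set of lattice points of a generalized polymatroid, as conjectured in \cite{MSS25}. They do so by realizing the coefficients as intersection numbers on a variety built over a Bott--Samelson tower. Cid-Ruiz \cite{CR26} extended the result to double Grothendieck polynomials. It follows that $\supp(\fG_w)$ is the union of the intervals between $\supp(\fS_w)$ and $\supp(\fG_w^\tp)$. To our knowledge, however, neither a formula for the rank function of the latter set nor an efficient membership test has been given.

We show that \eqref{eqn:fireworks} extends to all permutations once the upwards closure is taken geometrically. Let $B\subset GL_n(\CC)$ be the group of upper triangular matrices, and let $\CC^D$ be the space of $n\times n$ matrices supported on a diagram $D$. The \emph{Borel closure} of $D(w)$ is the irreducible variety
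\[
Y_w:=\overline{B\cdot\CC^{D(w)}}\ \subseteq\ \CC^{\overline{D(w)}}.
\]
A diagram $S$ is a \emph{basis} of $Y_w$ if the matrix entries in $S$ form a transcendence basis of $\CC(Y_w)$ over $\CC$. For $I\subseteq[n]$, let $\rho_w(I)$ be the dimension of the projection of $Y_w$ to the rows in $I$. Write $\gamma(I)=\sum_{i\in I}\gamma_i$, and let $\theta_w(I)$ be the maximum of $\alpha(I)$ on $\supp(\fS_w)$. The function $\theta_w$ is explicit; see Theorem~\ref{thm:fms}.

\begin{thm}\label{thm:main}
For every $w\in S_n$,
\begin{align*}
\supp(\fG_w)&=\bigcup_{\substack{\alpha\in\supp(\fS_w)\\ S\textup{ a basis of }Y_w}}[\alpha,\wt(S)]\\
&=\bigl\{\gamma\in\ZZ^n\colon \ell(w)-\theta_w([n]\setminus I)\le\gamma(I)\le\rho_w(I)\textup{ for all }I\subseteq[n]\bigr\}.
\end{align*}
Moreover, $\supp(\fG_w^\tp)$ is the set of weights of bases of $Y_w$, and $\rho_w(I)$ is the total degree of $\fG_w$ in the variables $x_i$, $i\in I$.
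\end{thm}

\begin{exa}
For $w=1423$ we have $D(w)=\{(2,2),(2,3)\}$, so $Y_w$ is the variety of $2\times2$ matrices of rank at most one. Any three of the four entries form a basis, which gives the weights $(2,1,0,0)$ and $(1,2,0,0)$. Indeed,
\[
\fG_{1423}=x_1^2+x_1x_2+x_2^2-x_1^2x_2-x_1x_2^2.
\]
\end{exa}

Theorem~\ref{thm:main} gives the exact range of validity of \eqref{eqn:fireworks}. Let $L_p(w)$ be the largest length of an increasing subsequence of $w$ that begins with $w(p)$.

\begin{cor}\label{cor:equality}
The following are equivalent for $w\in S_n$:
\begin{enumerate}
\item formula \eqref{eqn:fireworks} holds;
\item $\fG_w^\tp$ has a single term;
\item $Y_w=\CC^{\overline{D(w)}}$;
\item for each $p$, the word $w(p)\cdots w(n)$ has exactly $L_p(w)$ left-to-right maxima.
\end{enumerate}
\end{cor}

Fireworks permutations satisfy (4). The equivalence of (1) and (2) was conjectured in \cite[\S4]{CS25}; that part can also be deduced from \cite{NW26}.

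The number $\rho_w(I)$ is the generic rank of a Jacobian matrix, so Theorem~\ref{thm:main} suggests a randomized membership test. We show that randomness is not needed.

\begin{thm}\label{thm:algorithm}
There are deterministic polynomial time algorithms that compute $\rho_w(I)$ from $w$ and $I$, and that decide from $w$ and $\gamma$ whether $\mathbf x^\gamma$ occurs in $\fG_w$.
\end{thm}

Corollary~\ref{cor:double} extends the support formula and the algorithm to double Grothendieck polynomials.

The main step towards Theorem~\ref{thm:main} is to produce a monomial of $\fG_w$ from a basis of $Y_w$. We do this with representation theory, through the following identity.

\begin{thm}\label{thm:atom}
Let $w\in S_n$ and put $\kappa_p=n-L_p(w)$. Then $x_2x_3^2\cdots x_n^{n-1}\,\fG_w^\tp$ is a nonzero scalar multiple of the Demazure atom $A_\kappa$.
\end{thm}

In the Schubert and fireworks cases, the support is a Minkowski sum of simple pieces indexed by the columns of $D(w)$. Our last result indicates why the general answer is less elementary: any description of all Grothendieck supports contains a solution of Horn's problem (for which see \cite{KT99,Bel06}).

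\begin{thm}\label{thm:lr}
Let $\lambda,\mu,\nu$ be partitions in an $r\times m$ rectangle with $|\lambda|+|\mu|+|\nu|=rm$. Let $c_{\lambda\mu\nu}$ be the intersection number of the corresponding Schubert classes on $\mathrm{Gr}(r,r+m)$. For the permutation $w\in S_{4r+7m+9}$ of Definition~\ref{defn:lr},
\[
c_{\lambda\mu\nu}\neq0\iff (x_1x_2\cdots x_{r+2m+3})^{3(r+m+1)}\textup{ occurs in }\fG_w.
\]
\end{thm}

\section{Background}

\subsection*{Grothendieck polynomials}
Let $s_i$ exchange $x_i$ and $x_{i+1}$, and put $\partial_if=(f-s_if)/(x_i-x_{i+1})$. The polynomials $\fG_w$, $w\in S_n$, are determined by
\begin{equation}\label{eqn:recursion}
\fG_{w_0}=x_1^{n-1}x_2^{n-2}\cdots x_{n-1},\qquad
\fG_{ws_i}=\partial_i\bigl((1-x_{i+1})\fG_w\bigr)\quad\text{if }w(i)>w(i+1).
\end{equation}
The lowest and highest degree parts of $\fG_w$ are $\fS_w$ and $\fG_w^\tp$. The variable $x_n$ does not occur in $\fG_w$, and $s_i\fG_w=\fG_w$ when $w(i)<w(i+1)$. The \emph{support} of a polynomial is its set of exponent vectors. We write $\deg_I$ for the total degree in the variables $x_i$, $i\in I$.

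\begin{thm}[{\cite[\S1]{PSW24}}]\label{thm:psw}
For $w\in S_n$ we have $\deg\fG_w=\sum_p(n+1-p-L_p(w))$. If $u\in S_n$ satisfies $L_p(u)=L_p(w)$ for all $p$, then $\fG_u^\tp$ is a scalar multiple of $\fG_w^\tp$.
\end{thm}

\subsection*{Diagrams and supports}
A \emph{diagram} is a subset $D\subseteq[n]\times[n]$, drawn in matrix coordinates. Its \emph{weight} has $i$-th entry equal to the number of boxes in row $i$. Its \emph{upwards closure} $\overline D$ consists of the boxes weakly above a box of $D$ in the same column. The \emph{Rothe diagram} is
\[
D(w)=\{(p,w(q))\colon p<q,\ w(p)>w(q)\}.
\]
If $\wt(D(w))$ is weakly decreasing, then $w$ is called \emph{dominant}. In that case $D(w)$ is a Young diagram and $\fG_w=\mathbf x^{\wt(D(w))}$.

A set is \emph{M-convex} if it is the set of lattice points of an integral generalized permutahedron.

\begin{thm}[\cite{FMS18}]\label{thm:fms}
The support of $\fS_w$ is M-convex. It consists of the weights of the diagrams obtained from $D(w)$ by moving boxes up within their columns. Thus $\theta_w$ is the sum of the rank functions of the Schubert matroids of the columns of $D(w)$.
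\end{thm}

In particular, $\theta_w(I)$ can be computed by solving one bipartite matching problem for each column.

\begin{lem}[{see \cite[Chapters 41 and 44]{Sch03}}]\label{lem:polymatroid}
Let $\gamma\in\ZZ^n$.
\begin{enumerate}
\item Let $\mathcal B\subset\ZZ^n$ be M-convex and put $\theta(I)=\max_{\alpha\in\mathcal B}\alpha(I)$. Then $\theta$ is submodular. We have $\gamma\ge\alpha$ for some $\alpha\in\mathcal B$ if and only if $\gamma(I)\ge\theta([n])-\theta([n]\setminus I)$ for all $I$.
\item \textup{(Rado)} Given a matroid on $[n]\times[n]$, let $\rho(I)$ be the rank of $I\times[n]$. Then $\rho$ is submodular. If $\gamma\ge0$, then $\gamma\le\wt(S)$ for some basis $S$ if and only if $\gamma(I)\le\rho(I)$ for all $I$.
\end{enumerate}
\end{lem}

The next statement is the only input from \cite{NW26,CR26} to the proof of Theorem~\ref{thm:main}. It follows from \cite[Cor.~5.14]{NW26}. It also has a short independent proof using rational singularities: take the $\mathbf y$-exponents to be zero in \cite[Prop.~4.3]{CR26}.

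\begin{prop}\label{prop:interval}
Let $\beta\in\supp(\fG_w)$. There is $\alpha\in\supp(\fS_w)$ with $\alpha\le\beta$, and $[\alpha,\beta]\subseteq\supp(\fG_w)$ for every such $\alpha$.
\end{prop}

\subsection*{Demazure atoms}
The \emph{Demazure atoms} $A_\kappa$, $\kappa\in\ZZ_{\ge0}^n$, of \cite{LS90} are given by $A_\kappa=\mathbf x^\kappa$ for weakly decreasing $\kappa$, and
\[
A_{s_i\kappa}=x_{i+1}\,\partial_iA_\kappa\qquad\text{if }\kappa_i>\kappa_{i+1}.
\]
Let $\fn$ be the Lie algebra spanned by the matrix units $e_{pq}$, $p<q$. Consider the irreducible $GL_n$-module whose highest weight is the decreasing rearrangement of $\kappa$, and let $v_\kappa\ne0$ be a vector of weight $\kappa$ in it. The \emph{Demazure module} is $V_\kappa=U(\fn)v_\kappa$.

\begin{thm}\label{thm:demazure}
Let $t_{pq}$ denote the transposition of $p$ and $q$.
\begin{enumerate}
\item \textup{(\cite{Jos85,Pol89})} The annihilator of $v_\kappa$ in $U(\fn)$ is the left ideal generated by the elements $e_{pq}^{\,1+\max(0,\kappa_q-\kappa_p)}$, $p<q$.
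\item \textup{(\cite{LS90,Kas93}; cf.\ \cite{vdK89})} The quotient of $V_\kappa$ by the sum of the submodules $V_{t_{pq}\kappa}$, over all $p<q$ with $\kappa_p<\kappa_q$, has character $A_\kappa$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:weights}
Let $v$ be a vector of weight $\mu$ in a rational $GL_n$-module. Suppose that $e_{pq}^{\max(1,\kappa_q-\kappa_p)}v=0$ for all $p<q$. Then every weight of $U(\fn)v$ lies in $\mu-\kappa+\supp(A_\kappa)$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:demazure}(1), the assignment $v_\kappa\mapsto v$ defines a surjection $V_\kappa\to U(\fn)v$ that shifts weights by $\mu-\kappa$. If $p<q$ and $\kappa_p<\kappa_q$, then $v_{t_{pq}\kappa}$ is a multiple of $e_{pq}^{\kappa_q-\kappa_p}v_\kappa$, so it maps to zero. Now apply Theorem~\ref{thm:demazure}(2).
\end{proof}

\section{Monomials from bases of the Borel closure}

The goal of this section is Theorem~\ref{thm:main}. We first bound the partial degrees of $\fG_w$ by $\rho_w$ (Proposition~\ref{prop:upper}). We then prove Theorem~\ref{thm:atom} and use it to show that every basis of $Y_w$ gives a monomial (Proposition~\ref{prop:lower}).

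For $I\subseteq[n]$, let $B_I$ be the space of $|I|\times n$ matrices, with rows labeled by the elements of $I$ in increasing order, in which the row labeled $j$ vanishes in columns $1,\dots,j-1$. The variety $Y_{w,I}=\overline{B_I\cdot\CC^{D(w)}}$ is irreducible of dimension $\rho_w(I)$.

\begin{lem}\label{lem:rho}
Suppose $i<n$, $i\in I$ and $i+1\notin I$, and put $J=s_iI$. Then $\rho_w(J)\le\rho_w(I)$. If $w(i)>w(i+1)$, then $\rho_w(J)<\rho_w(I)$ and $\rho_{ws_i}(I)<\rho_w(I)$.
\end{lem}
\begin{proof}
We have $B_J\subseteq B_I$, so $Y_{w,J}\subseteq Y_{w,I}$.

Suppose that $w(i)>w(i+1)=:c$. The diagram $D(ws_i)$ is obtained from $D(w)$ by deleting $(i,c)$ and exchanging rows $i$ and $i+1$. Since $i+1\notin I$, the space $B_I$ is stable under exchanging columns $i$ and $i+1$. Hence
\[
Y_{ws_i,I}=\overline{B_I\cdot\CC^{D(w)\setminus\{(i,c)\}}}\subseteq Y_{w,I}.
\]
The box $(i,c)$ is the lowest in its column of $D(w)$, so $(bN)_{ic}=b_{ii}N_{ic}$ for $b\in B_I$ and $N\in\CC^{D(w)}$. This coordinate is not identically zero on $Y_{w,I}$, but it vanishes on $Y_{w,J}$ and on $Y_{ws_i,I}$. Both inclusions are therefore strict.
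\end{proof}

\begin{prop}\label{prop:upper}
We have $\deg_I\fG_w\le\rho_w(I)$ for all $w\in S_n$ and $I\subseteq[n]$.
\end{prop}
\begin{proof}
We induct on $\sum_{i\in I}(n+1-i)$, treating all $w$ at once. The case $I=\emptyset$ is trivial. If $n\in I$, then $\deg_I\fG_w=\deg_{I\setminus\{n\}}\fG_w\le\rho_w(I\setminus\{n\})\le\rho_w(I)$. Otherwise put $i=\max I$ and $J=s_iI$.

\textbf{Case 1: $w(i)<w(i+1)$.} By symmetry of $\fG_w$, induction and Lemma~\ref{lem:rho},
\[
\deg_I\fG_w=\deg_J\fG_w\le\rho_w(J)\le\rho_w(I).
\]

\textbf{Case 2: $w(i)>w(i+1)$.} Rewrite \eqref{eqn:recursion} as
\[
(1-x_{i+1})\fG_w=(x_i-x_{i+1})\fG_{ws_i}+(1-x_i)\,s_i\fG_w.
\]
Apply Case 1 to $(ws_i,I)$, induction to $(w,J)$, and then Lemma~\ref{lem:rho}. This gives
\[
\deg_I\fG_w\le1+\max(\deg_I\fG_{ws_i},\deg_J\fG_w)\le1+\max(\rho_{ws_i}(I),\rho_w(J))\le\rho_w(I).\qedhere
\]
\end{proof}

The proof of Theorem~\ref{thm:atom} uses the operator $f\mapsto\partial_i(x_{i+1}f)$, which was applied to top degree parts in \cite[\S6]{PSW24}. Conjugating it by a staircase monomial gives the atom operator.

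\begin{proof}[Proof of Theorem~\ref{thm:atom}]
For a word $L\in[n]^n$, put $\widetilde L=(L_1,\dots,L_n,n,n-1,\dots,1)$. Let $u_L\in S_{2n}$ be the permutation such that, for $p<q$,
\[
u_L(p)<u_L(q)\iff\widetilde L_p>\widetilde L_q.
\]
Then $L_p(u_L)=\widetilde L_p$ for all $p$. By Theorem~\ref{thm:psw}, rearranging $L$ does not change $\deg\fG_{u_L}$. Put $\eta=(n,n-1,\dots,1)$ and $n-L=(n-L_1,\dots,n-L_n)$. We claim that
\begin{equation}\label{eqn:uL}
\fG^\tp_{u_L}=\pm\,\mathbf x^\eta A_{n-L}.
\end{equation}

Suppose that $L$ is weakly increasing. Then row $p$ of $D(u_L)$ has $(n-p)+(n+1-L_p)$ boxes for $p\le n$, and the other rows are empty. So $u_L$ is dominant and \eqref{eqn:uL} holds.

Suppose next that \eqref{eqn:uL} holds for $L$ and that $L_i<L_{i+1}$. Then $u_L(i)>u_L(i+1)$ and $u_{s_iL}=u_Ls_i$. The two Grothendieck polynomials have the same degree, so \eqref{eqn:recursion} gives
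\[
\fG^\tp_{u_{s_iL}}=-\partial_i(x_{i+1}\fG^\tp_{u_L})=\mp\,\mathbf x^\eta x_{i+1}\partial_iA_{n-L}=\mp\,\mathbf x^\eta A_{n-s_iL}.
\]
Here we used that $x_{i+1}\mathbf x^\eta$ is symmetric in $x_i$ and $x_{i+1}$. Every word is reached from a weakly increasing one by such steps, so \eqref{eqn:uL} follows.

Given $w\in S_n$, let $w'\in S_{2n}$ have one-line notation $w(1)+n,\dots,w(n)+n,1,\dots,n$. Then $\fG_{w'}=(x_1\cdots x_n)^n\fG_w$. Indeed, this holds for $w=w_0$ because $w_0'$ is dominant, and it is preserved by \eqref{eqn:recursion}. Taking $L=(L_1(w),\dots,L_n(w))$, we have $L_p(w')=\widetilde L_p$ for all $p$. By Theorem~\ref{thm:psw}, $(x_1\cdots x_n)^n\fG_w^\tp$ is proportional to $\mathbf x^\eta A_{n-L}$, as required.
\end{proof}

From now on $w$ is fixed, and \emph{we give column $w(q)$ the label $q$}. Row $p$ of $D(w)$ then occupies the columns
\[
C_p=\{q>p\colon w(q)<w(p)\}.
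\]
Let $N\in\CC^{D(w)}$ be general, with rows $N_1,\dots,N_n$. Define
\[
R(p,t)=\CC^{\{q>p\,\colon w(q)<t\}}+\spn(N_{p+1},\dots,N_n),\qquad R_p=R(p,w(p)).
\]
The differential of the multiplication map $B\times\CC^{D(w)}\to Y_w$ at $(b,N)$ has image $b\,T_N$, where $T_N=\mathrm{Lie}(B)\,N+\CC^{D(w)}$. The space $T_N$ consists of the matrices whose $p$-th row lies in $R_p$ for each $p$.

\begin{lem}\label{lem:tangent}
Write $L_p=L_p(w)$. Then $\dim R_p=n+1-p-L_p$, and for $p<q$,
\[
\dim R_q/(R_p\cap R_q)\le\max(0,L_p-L_q-1).
\]
\end{lem}
\begin{proof}
Fix $p$ and $t$, and let $X=\{q>p\colon w(q)\ge t\}$. Let $\lambda(p,t)$ be the largest length of an increasing subsequence of $w$ with positions in $X$. The inversions of $w$ form a strict partial order on $X$, whose antichains are these increasing subsequences.

The submatrix $N[X,X]$ has independent general entries at the relations of this order and zeros elsewhere. Its rank is thus the size of a maximum matching in the bipartite graph of relations. This is $|X|$ minus the least number of chains partitioning $X$, which equals $|X|-\lambda(p,t)$ by Dilworth's theorem. The rows $N_j$ with $j>p$ and $j\notin X$ vanish on the columns $X$. Therefore
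\[
\dim R(p,t)=n-p-\lambda(p,t).
\]
As $\lambda(p,w(p))=L_p-1$, the first claim follows.

Let $p<q$. If $w(p)>w(q)$, then $R_q\subseteq R_p$. Otherwise $R_p+R_q\subseteq R(p,w(q))$ and $\lambda(p,w(q))\ge L_q$. Hence $\dim(R_p+R_q)/R_p\le L_p-1-L_q$.
\end{proof}

\begin{prop}\label{prop:lower}
If $S$ is a basis of $Y_w$, then $\wt(S)\in\supp(\fG_w^\tp)$.
\end{prop}

The proof follows the pattern of Kra\'skiewicz--Pragacz modules \cite{KP04}, with the tangent space $T_N$ in the place of $\CC^{D(w)}$.

\begin{proof}
By generic smoothness, $d:=\dim T_N=\dim Y_w=|S|$, and the projection $b\,T_N\to\CC^S$ is an isomorphism for general $(b,N)$. Let $GL_n$ act on $\bigwedge^d\CC^{n\times n}$ through left multiplication, and let $v$ span $\bigwedge^dT_N$. The Pl\"ucker coordinate of $bv$ indexed by $S$ is nonzero. The vector $v$ has weight $\mu=(\dim R_1,\dots,\dim R_n)$, so $U(\fn)v$ is $B$-stable and contains $bv$. Hence $\wt(S)$ is a weight of $U(\fn)v$.

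Fix $p<q$ and put $m=\dim R_q/(R_p\cap R_q)$. Write $v$ as the wedge product of bases of the rows of $T_N$, choosing the basis of $R_q$ to extend a basis of $R_p\cap R_q$. The element $\exp(te_{pq})=1+te_{pq}$ fixes all factors outside row $q$. It changes each factor from $R_p\cap R_q$ by a vector in row $p$ of $T_N$, which does not affect the product. So $\exp(te_{pq})v$ has degree at most $m$ in $t$, that is, $e_{pq}^{m+1}v=0$.

Put $\kappa_p=n-L_p(w)$. By Lemma~\ref{lem:tangent}, we have $m+1\le\max(1,\kappa_q-\kappa_p)$ and $\mu-\kappa=-(0,1,\dots,n-1)$. Corollary~\ref{cor:weights} and Theorem~\ref{thm:atom} now give
\[
\wt(S)\in\supp(A_\kappa)-(0,1,\dots,n-1)=\supp(\fG_w^\tp).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bases of $Y_w$ are the bases of an algebraic matroid on $[n]\times[n]$, in which $I\times[n]$ has rank $\rho_w(I)$. By Theorem~\ref{thm:fms} and Lemma~\ref{lem:polymatroid}, the union of intervals in the statement equals the set defined by the inequalities. This set contains $\supp(\fG_w)$ by Propositions~\ref{prop:interval} and~\ref{prop:upper}. It is contained in $\supp(\fG_w)$ by Propositions~\ref{prop:interval} and~\ref{prop:lower}.

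All bases have the same size, so the top degree exponents are exactly the vectors $\wt(S)$. Finally, a maximal independent subset of $I\times[n]$ extends to a basis $S$. Then $\wt(S)(I)=\rho_w(I)$, so $\deg_I\fG_w=\rho_w(I)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equality}]
Theorem~\ref{thm:main} gives (3)$\Rightarrow$(1), and (1)$\Rightarrow$(2) is clear.

Let $b$ be the upper triangular matrix of ones. Row $p$ of $b\cdot\CC^{D(w)}$ takes every value allowed by $\overline{D(w)}$, so $\rho_w(\{p\})=\wt(\overline{D(w)})_p$. If (2) holds, then all bases have the same weight, whose $p$-th entry must be $\rho_w(\{p\})$. Hence $\dim Y_w=|\overline{D(w)}|$, which gives (3).

Let $m_p$ be the number of left-to-right maxima of $w(p)\cdots w(n)$. Then $m_p\le L_p(w)$ and $\wt(\overline{D(w)})_p=n+1-p-m_p$. By Lemma~\ref{lem:tangent}, the codimension of $Y_w$ in $\CC^{\overline{D(w)}}$ is $\sum_p(L_p(w)-m_p)$. So (3) and (4) are equivalent.
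\end{proof}

\section{Deciding membership in $\supp(\fG_w)$}

We now prove Theorem~\ref{thm:algorithm}. We give a first-order condition under which the Jacobian of $(b,N)\mapsto bN$ has maximal rank (Proposition~\ref{prop:stationary}), and we reach a point satisfying it by local search. The idea of stratifying by the ranks of a kernel element comes from the dimension counts of Schofield \cite{Sch92} and Belkale \cite{Bel06}.

Fix $w$ and $I$. Put $I_p=I\cap[p]$ and $\Delta=\{(i,q)\in I\times[n]\colon i<q\}$. A point $z$ of $Z=B_I\times\CC^{D(w)}$ consists of columns $\sigma_p\in\CC^{I_p}$ and rows $N_p\in\CC^{C_p}$. The multiplication map is
\[
\Phi\colon Z\to\CC^\Delta,\qquad\Phi(z)=\sum_p\sigma_pN_p.
\]
For $\Xi\in\CC^\Delta$, let $\Xi_p$ be the submatrix on $I_p\times C_p$. Under the standard pairing, $\Xi$ annihilates the image of $d\Phi_z$ if and only if
\begin{equation}\label{eqn:kernel}
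\sigma_p^{\mathsf T}\,\Xi_p=0\quad\text{and}\quad\Xi_p\,N_p^{\mathsf T}=0\qquad\text{for all }p.
\end{equation}
Write this system as $M(z)\Xi=0$. The matrix $M(z)$ is the transpose of $d\Phi_z$. It is linear in $z$, and $\rho_w(I)=\max_z\rk M(z)$.

\begin{defn}
Let $0\le h\le j\le n$ with $j\le h+1$. The \emph{windows of type $(h,j)$} are the rectangles
\[
I_h\times\{q>j\colon w(q)<t\}\subseteq\Delta,\qquad t\in[n].
\]
We write $\Xi_W$ for the submatrix of $\Xi$ on a window $W$. The \emph{stratum} $\Sigma(\Xi)\subseteq\CC^\Delta$ is the scheme-theoretic intersection, over all windows $W$, of the locally closed varieties $\{\Xi'\colon\rk\Xi'_W=\rk\Xi_W\}$.
\end{defn}

There are at most $3n^2$ windows, and each $I_p\times C_p$ is one of them. The Zariski tangent space of $\Sigma(\Xi)$ at $\Xi$ consists of the $\dot\Xi$ such that
\begin{equation}\label{eqn:rank-tangent}
\dot\Xi_W(\ker\Xi_W)\subseteq\im\Xi_W\qquad\text{for all windows }W.
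\end{equation}

\begin{lem}\label{lem:smooth}
Every stratum $\Sigma(\Xi)$ is smooth.
\end{lem}
\begin{proof}
Order the types as $(n,n),(n-1,n),(n-1,n-1),\dots,(0,1),(0,0)$. Let $\Sigma_{h,j}$ be the scheme of fillings of the columns $q>j$ of $\Delta$ that satisfy the rank conditions of type $(h,j)$ and of all earlier types. Then $\Sigma_{n,n}$ is a point and $\Sigma_{0,0}=\Sigma(\Xi)$. We show that each step preserves smoothness.

Suppose that $\Sigma_{h,j}$ is smooth. Over it, the column spans of the windows of type $(h,j)$ form a chain of subbundles $\Gamma_1\subseteq\dots\subseteq\Gamma_n$ of the trivial bundle $\CC^{I_h}$. Let $\xi\in\CC^{I_h}$ be a variable vector. Prescribing the rank of $\Gamma_t+\CC\xi$ cuts out either the subbundle $\{\xi\in\Gamma_t\}$, with its reduced structure, or its complement. The $\Gamma_t$ are nested, so the closed conditions among these reduce to a single one. Hence any collection of such conditions defines an open subset $\mathcal V$ of a vector bundle over $\Sigma_{h,j}$. In particular, $\mathcal V$ is smooth.

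\textbf{From $(j-1,j)$ to $(j-1,j-1)$.} We adjoin column $j$, which is a vector $\xi\in\CC^{I_{j-1}}$. The new conditions prescribe the rank of $\Gamma_t+\CC\xi$ for $t>w(j)$. So $\Sigma_{j-1,j-1}$ has the form $\mathcal V$.

\textbf{From $(j,j)$ to $(j-1,j)$.} If $j\notin I$, nothing changes. If $j\in I$, the new windows are obtained by deleting row $j$, and their cokernels are $\CC^{I_j}/(\Gamma_t+\CC e_j)$. Thus $\Sigma_{j-1,j}$ is the fiber over $e_j$ of the map $\xi\colon\mathcal V\to\CC^{I_j}$, for a suitable $\mathcal V$.

Every window imposed so far contains all the rows $I_j$. Hence $GL(\CC^{I_j})$ acts on $\Sigma_{j,j}$ and on $\mathcal V$ by row operations, and the map $\xi$ is equivariant. The action on $\CC^{I_j}\setminus\{0\}$ is transitive. By generic smoothness, every fiber over a nonzero vector is smooth.
\end{proof}

\begin{defn}
Suppose $M(z)\Xi=0$, and let
\[
\mathcal T=\{(\dot z,\dot\Xi)\in Z\times\CC^\Delta\colon M(z)\dot\Xi+M(\dot z)\Xi=0\}.
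\]
The pair $(z,\Xi)$ is \emph{stationary} if the projection $\mathcal T\to Z$ is surjective and every $(\dot z,\dot\Xi)\in\mathcal T$ satisfies \eqref{eqn:rank-tangent}.
\end{defn}

\begin{prop}\label{prop:stationary}
If $(z,\Xi)$ is stationary, then $\rk M(z)=\rho_w(I)$.
\end{prop}
\begin{proof}
Let $\mathcal W\subseteq Z\times\Sigma(\Xi)$ be the subscheme defined by \eqref{eqn:kernel}. Each submatrix on $I_p\times C_p$ has constant rank on $\Sigma(\Xi)$, and \eqref{eqn:kernel} says that $\sigma_p$ and $N_p$ lie in its left and right kernels. So $\mathcal W$ is a vector bundle over $\Sigma(\Xi)$, and it is smooth by Lemma~\ref{lem:smooth}.

The tangent space of $\mathcal W$ at $(z,\Xi)$ consists of the elements of $\mathcal T$ satisfying \eqref{eqn:rank-tangent}. By stationarity this is all of $\mathcal T$, and $\mathcal W\to Z$ is a submersion at $(z,\Xi)$, of relative dimension $\dim\ker M(z)$. The fiber over $z'$ is contained in $\ker M(z')$. Hence $\dim\ker M(z')\ge\dim\ker M(z)$ for all $z'$ in a neighborhood of $z$. Such a neighborhood is Zariski dense, so $\rk M(z)$ is maximal.
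\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Put $H=4n^5$. A \emph{state} consists of:
\begin{itemize}
\item a point $z\in Z$ with coordinates in $\{0,\dots,H\}$;
\item an invertible $r\times r$ submatrix of $M(z)$, the \emph{pivot}, where $r=\rk M(z)$;
\item a vector $y$ with entries in $\{0,\dots,H\}$, indexed by the nonpivot columns of $M(z)$.
\end{itemize}
Let $\Xi(z,y)$ be the unique solution of the $r$ pivot equations whose nonpivot coordinates are $y$. It lies in $\ker M(z)$. The \emph{score} of the state is $\sum_W\rk\Xi(z,y)_W$, the sum being over all windows.

Start from $z=0$ and $y=0$. A \emph{move} replaces one coordinate of $(z,y)$ by another element of $\{0,\dots,H\}$. We accept a move in two cases:
\begin{itemize}
\item $\rk M(z)$ increases, in which case we choose a new pivot and reset $y=0$;
\item $\rk M(z)$ is unchanged, the pivot remains invertible, and the score increases.
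\end{itemize}
We stop when no move is accepted. The rank is at most $n^2$ and the score is at most $3n^3$, so $O(n^5)$ moves are accepted. Each state has polynomially many moves, and each is tested by linear algebra over $\QQ$ on data of polynomial size. The procedure therefore runs in polynomial time.

We claim that $(z,\Xi)$ is stationary in the final state, where $\Xi=\Xi(z,y)$. Replace one coordinate of $(z,y)$ by an indeterminate $t$, and call the results $z(t)$ and $\Xi(t)$.

First, $M(z(t))$ has rank $r$ over $\QQ(t)$. Otherwise some minor of size $r+1$ would be a nonzero polynomial of degree at most $n^2\le H$. It would be nonzero at a point of $\{0,\dots,H\}$, which would give an accepted move. It follows that $M(z(t))\Xi(t)=0$ identically.

Second, each $\Xi(t)_W$ has rank $\rk\Xi_W$ over $\QQ(t)$. To see this, let $\delta(t)$ be the determinant of the pivot. By Cramer's rule, $\delta(t)$ and the entries of $\delta(t)\Xi(t)$ are polynomials of degree at most $n^2$. For each $W$, choose a nonzero minor of $\delta(t)\Xi(t)_W$ of the largest possible size. The product of these minors and $\delta(t)$ has degree at most $3n^2\cdot n\cdot n^2+n^2\le H$. So there is a value of $t$ in $\{0,\dots,H\}$ at which the pivot is invertible and all windows attain their ranks over $\QQ(t)$. These ranks are at least the current ones. If any were larger, a move would be accepted.

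Thus the velocity of the curve $(z(t),\Xi(t))$ at the current point lies in $\mathcal T$ and satisfies \eqref{eqn:rank-tangent}. Now let the chosen coordinate range over all coordinates of $(z,y)$. Since the pivot is invertible, the resulting velocities span the solution space of the $r$ linearized pivot equations. That space contains $\mathcal T$ and surjects onto $Z$. Hence it equals $\mathcal T$, and $(z,\Xi)$ is stationary. By Proposition~\ref{prop:stationary}, the final value of $r$ is $\rho_w(I)$.

Finally, by Theorem~\ref{thm:main}, the monomial $\mathbf x^\gamma$ occurs in $\fG_w$ if and only if the two submodular functions
\[
I\mapsto\rho_w(I)-\gamma(I),\qquad I\mapsto\gamma(I)+\theta_w([n]\setminus I)-\ell(w)
\]
are nonnegative. Both can be evaluated in polynomial time, so both can be minimized in polynomial time \cite[Chapter 45]{Sch03}.
\end{proof}

The double Grothendieck polynomials $\fG_w(\mathbf x;\mathbf y)$ satisfy the recursion in \eqref{eqn:recursion}, starting from $\prod_{i+j\le n}(x_i+y_j-x_iy_j)$. The lowest degree part is
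\[
\fS_w(\mathbf x;\mathbf y)=\sum_P\prod_{(i,j)\in P}(x_i+y_j),
\]
where $P$ ranges over the sets of crosses of the reduced pipe dreams of $w$ \cite{FK96}.

\begin{cor}\label{cor:double}
A monomial $\mathbf x^\gamma\mathbf y^{\gamma'}$ occurs in $\fG_w(\mathbf x;\mathbf y)$ if and only if it is a multiple of a monomial of $\fS_w(\mathbf x;\mathbf y)$ and satisfies $\gamma(I)\le\rho_w(I)$ and $\gamma'(I)\le\rho_{w^{-1}}(I)$ for all $I$. This can be decided in deterministic polynomial time.
\end{cor}
\begin{proof}
Cid-Ruiz \cite[\S5]{CR26} shows that the support is the union of the intervals between $\supp\fS_w(\mathbf x;\mathbf y)$ and $\supp(\fG_w^\tp)\times\supp(\fG_{w^{-1}}^\tp)$. So the first claim follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:polymatroid}(2).

Put $F_w=\fS_w(\mathbf x;\mathbf y)$. Its support is M-convex \cite{CCMM23}. By Lemma~\ref{lem:polymatroid}(1) and the previous proof, it suffices to compute the degree $\deg_KF_w$ in any given set $K$ of variables. If $K=\{y_j\colon j\in J\}$, this degree is $\theta_{w^{-1}}(J)$, by transposing pipe dreams. Otherwise let $i$ be maximal with $x_i\in K$. If $i=n$, we may delete $x_n$ from $K$. If $w(i)<w(i+1)$, we may replace $K$ by $s_iK$.

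If $w(i)>w(i+1)$, then $F_w=(x_i-x_{i+1})F_{ws_i}+s_iF_w$. The parts of highest $K$-degree of both summands have nonnegative coefficients, and $F_{ws_i}$ is fixed by $s_i$. Hence
\[
\deg_KF_w=\max\bigl(1+\deg_{s_iK}F_{ws_i},\ \deg_{s_iK}F_w\bigr).
\]
By the exchange property, each reduced pipe dream of $w$ becomes one of $ws_i$ when a suitable cross is deleted. So the first term attains the maximum. At most $n^2$ of these steps remove all $x$-variables from $K$.
\end{proof}

\section{Littlewood--Richardson coefficients inside Grothendieck supports}

It remains to prove Theorem~\ref{thm:lr}. Theorem~\ref{thm:main} reduces it to a computation of the Jacobian of $\Phi$, which we compare with the tangent space criterion for Schubert intersections. Write $\CC^\lambda\subseteq\CC^r\otimes\CC^m$ for the space of matrices supported on the Young diagram of $\lambda$.

\begin{lem}[\cite{Bel06,PS08}]\label{lem:transverse}
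For $\lambda,\mu,\nu$ as in Theorem~\ref{thm:lr}, we have $c_{\lambda\mu\nu}\ne0$ if and only if general $GL_r\times GL_m$-translates of $\CC^\lambda$, $\CC^\mu$ and $\CC^\nu$ span $\CC^r\otimes\CC^m$.
\end{lem}

For permutations $u\in S_a$ and $v\in S_b$, the permutation $u\oplus v$ is the word $u$ followed by the word $v$ shifted up by $a$. The permutation $u\ominus v$ is $u$ shifted up by $b$, followed by $v$.

\begin{defn}\label{defn:lr}
Put $s=r+m+1$, $l=2m+3$ and $k=r+l$. Let $v_\lambda\in S_s$ be the dominant permutation whose diagram has row lengths $\lambda_a+r+1-a$ for $a\in[r]$. Define $v_\mu$ and $v_\nu$ likewise, and set
\[
w=\mathrm{id}_k\oplus\bigl(\mathrm{id}_l\ominus(v_\lambda\oplus v_\mu\oplus v_\nu)\bigr).
\]
\end{defn}

The diagram $D(w)$ has $3s$ nonempty columns. Its first $k$ rows are empty, and each of the next $l$ rows meets all $3s$ columns. Below them lie the diagrams of $v_\lambda$, $v_\mu$ and $v_\nu$, in disjoint rows and columns.

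\begin{lem}\label{lem:lr}
We have $\rho_w([k])=3ks$ if and only if $c_{\lambda\mu\nu}\ne0$.
\end{lem}
\begin{proof}
Take $I=[k]$ and let $z$ be general. The image of $d\Phi_z$ is
\[
\sum_{p>k}\bigl(\sigma_p\otimes\CC^{C_p}+\CC^k\otimes N_p\bigr)\subseteq\CC^k\otimes\CC^{3s}.
\]
Put $E=\CC^k/\spn(\sigma_{k+1},\dots,\sigma_{k+l})$ and $F=\CC^{3s}/\spn(N_p\colon p>k)$. The cokernel of the displayed inclusion is $(E\otimes F)/(U_\lambda+U_\mu+U_\nu)$. Here $U_\lambda$ is the image of the sum of the spaces $\sigma_p\otimes\CC^{C_p}$ over the $r$ nonempty rows of $v_\lambda$, and similarly for $\mu$ and $\nu$.

The vector $N_p$ in the $a$-th row of $v_\lambda$ has its last nonzero entry in the $(\lambda_a+r+1-a)$-th column of that block. These positions are strictly decreasing in $a$. So the quotient $F_\lambda$ of $\CC^s$ by these $r$ vectors has dimension $m+1$, and the corresponding spaces $\CC^{C_p}$ map onto a chain of subspaces of $F_\lambda$ of dimensions $\lambda_1,\dots,\lambda_r$.

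The space $F$ is the quotient of $F_\lambda\oplus F_\mu\oplus F_\nu$ by $l$ general vectors. Thus $\dim F=3(m+1)-l=m$, and the three chains map to three general partial flags in $F$. Also $\dim E=r$, and the vectors $\sigma_p$ of the three blocks give three general bases of $E$. Hence $U_\lambda$, $U_\mu$ and $U_\nu$ are general translates of $\CC^\lambda$, $\CC^\mu$ and $\CC^\nu$. Now apply Lemma~\ref{lem:transverse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lr}]
Let $\mathbf x^\gamma=(x_1\cdots x_k)^{3s}$. We always have $\rho_w([k])\le3ks$. If $\gamma\in\supp(\fG_w)$, then equality holds by Theorem~\ref{thm:main}, so $c_{\lambda\mu\nu}\ne0$ by Lemma~\ref{lem:lr}.

Conversely, suppose $c_{\lambda\mu\nu}\ne0$. By Lemma~\ref{lem:lr}, the $3ks$ entries in the first $k$ rows and the nonempty columns are algebraically independent on $Y_w$. So $\gamma\le\wt(S)$ for some basis $S$. Each column of $D(w)$ has at most $l+r=k$ boxes. Moving all boxes to the top therefore gives $\alpha\in\supp(\fS_w)$ with $\alpha\le\gamma$, by Theorem~\ref{thm:fms}. Theorem~\ref{thm:main} gives $\gamma\in\supp(\fG_w)$.
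\end{proof}

Our formula for $\rho_w$ and our algorithm are linear algebraic. Since the nonvanishing of $c_{\lambda\mu\nu}$ is governed by hives \cite{KT99}, Theorem~\ref{thm:lr} suggests what a combinatorial version would have to look like.

\begin{question}
Is $\rho_w(I)$ the value of an explicit linear program of polynomial size that generalizes the hive inequalities?
\end{question}

\begin{thebibliography}{CCMM23}
\bibitem[ARY21]{ARY21} A.~Adve, C.~Robichaux and A.~Yong, \emph{An efficient algorithm for deciding vanishing of Schubert polynomial coefficients}, Adv. Math. 383 (2021).
\bibitem[Bel06]{Bel06} P.~Belkale, \emph{Geometric proofs of Horn and saturation conjectures}, J. Algebraic Geom. 15 (2006).
\bibitem[CCMM23]{CCMM23} F.~Castillo, Y.~Cid-Ruiz, F.~Mohammadi and J.~Monta\~no, \emph{Double Schubert polynomials do have saturated Newton polytopes}, Forum Math. Sigma 11 (2023).
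\bibitem[CR26]{CR26} Y.~Cid-Ruiz, \emph{On the support of double Grothendieck polynomials}, arXiv:2609.30675.
\bibitem[CS25]{CS25} J.~C.-A.~Chou and L.~Setiabrata, \emph{Newton polytopes of fireworks Grothendieck polynomials}, arXiv:2508.09107.
\bibitem[FK96]{FK96} S.~Fomin and A.~N.~Kirillov, \emph{The Yang--Baxter equation, symmetric functions, and Schubert polynomials}, Discrete Math. 153 (1996).
\bibitem[FMS18]{FMS18} A.~Fink, K.~M\'esz\'aros and A.~St.~Dizier, \emph{Schubert polynomials as integer point transforms of generalized permutahedra}, Adv. Math. 332 (2018).
\bibitem[Haf26]{Haf26} E.~S.~Hafner, \emph{Supports of Castelnuovo--Mumford polynomials}, arXiv:2602.02448.
\bibitem[HMSS24]{HMSS24} E.~S.~Hafner, K.~M\'esz\'aros, L.~Setiabrata and A.~St.~Dizier, \emph{M-convexity of Grothendieck polynomials via bubbling}, arXiv:2306.08597.
\bibitem[Jos85]{Jos85} A.~Joseph, \emph{On the Demazure character formula}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
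\bibitem[Kas93]{Kas93} M.~Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).
\bibitem[KP04]{KP04} W.~Kra\'skiewicz and P.~Pragacz, \emph{Schubert functors and Schubert polynomials}, European J. Combin. 25 (2004).
\bibitem[KT99]{KT99} A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\CC)$ tensor products I}, J. Amer. Math. Soc. 12 (1999).
\bibitem[LS82]{LS82} A.~Lascoux and M.-P.~Sch\"utzenberger, \emph{Structure de Hopf de l'anneau de cohomologie et de l'anneau de Grothendieck d'une vari\'et\'e de drapeaux}, C. R. Acad. Sci. Paris 295 (1982).
\bibitem[LS90]{LS90} A.~Lascoux and M.-P.~Sch\"utzenberger, \emph{Keys and standard bases}, in Invariant Theory and Tableaux, IMA Vol. Math. Appl. 19, Springer, 1990.
\bibitem[MSS25]{MSS25} K.~M\'esz\'aros, L.~Setiabrata and A.~St.~Dizier, \emph{On the support of Grothendieck polynomials}, arXiv:2201.09452.
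\bibitem[NW26]{NW26} K.-H.~Nguyen-Dang and Z.~Wang, \emph{Chern flow and Chern moment algebras}, arXiv:2609.02850.
\bibitem[Pol89]{Pol89} P.~Polo, \emph{Vari\'et\'es de Schubert et excellentes filtrations}, Ast\'erisque 173--174 (1989).
\bibitem[PS08]{PS08} K.~Purbhoo and F.~Sottile, \emph{The recursive nature of cominuscule Schubert calculus}, Adv. Math. 217 (2008).
\bibitem[PSW24]{PSW24} O.~Pechenik, D.~E.~Speyer and A.~Weigandt, \emph{Castelnuovo--Mumford regularity of matrix Schubert varieties}, Selecta Math. 30 (2024).
\bibitem[Sch92]{Sch92} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).
\bibitem[Sch03]{Sch03} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.
\bibitem[vdK89]{vdK89} W.~van der Kallen, \emph{Longest weight vectors and excellent filtrations}, Math. Z. 201 (1989).
\end{thebibliography}
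\end{document}
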